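\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{con}[thm]{Conjecture}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\fib}{fib}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Tor}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}

\title{The Least Category of a Dominating Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine, up to a logarithm of the dimension, the optimal lower bound for
the Lusternik--Schnirelmann category of the domain of a degree one map.
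\begin{thm}\label{main}
Let $N$ be a closed oriented smooth manifold of dimension $n\ge2$, and let
$e(N)$ be its Toomer invariant in oriented bordism. The least category $\mu(N)$
of a closed oriented manifold that maps onto $N$ with degree one satisfies
$$e(N)\le\mu(N)\le e(N)+\log_2(n+2).$$
\end{thm}
\noindent
The error term is sharp up to a factor $2+o(1)$. For normal maps the least
category equals $\cat(N\times\Tor^n)-n$ with an error of at most one.
\end{abstract}

\section{Introduction}
\begin{defn}
The category $\cat f$ of a map $f:K\to X$ to a connected space is the least $k$
for which $K$ is a union of $k+1$ open sets on each of which $f$ is
null-homotopic. The Lusternik--Schnirelmann category $\cat X$ is the category of
the identity of $X$.
\end{defn}
Every smooth function on a closed manifold $M$ has more than $\cat M$ critical
points. One would therefore like to know how much of the category of a manifold
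is inherited by the manifolds that dominate it. The expected answer was the
following~\cite{Ru1}.
\begin{con}[Rudyak's Conjecture]\label{rud}
A closed oriented manifold $M$ admitting a degree one map onto $N$ has
$\cat M\ge\cat N$.
\end{con}
Rudyak proved this for stably parallelizable manifolds in a metastable
range~\cite{Ru1}, and for all manifolds of dimension at most $4$~\cite{Ru2}.
Dranishnikov and Kundu proved it for simply connected spin manifolds of
dimension at most $8$~\cite{DK}. Our starting point is the following extension
of Rudyak's first result.
\begin{thm}[Dranishnikov and Scott \cite{DS}]
The conjecture holds for normal maps onto an $(r-1)$-connected manifold $N$ with
$\dim N\le2r\cat N-3$.
\end{thm}

These results describe situations in which the conjectured bound is valid. Here
we ask for the true bound, for an arbitrary target $N$. By definition it is the
number $\mu(N)$ of Theorem~\ref{main}, and the conjecture says that
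$\mu(N)=\cat N$.

One source of lower bounds is known. Rudyak~\cite{Ru2} observed that $\mu(N)$ is
at least the Toomer invariant of $N$ in any cohomology theory in which oriented
manifolds satisfy Poincar\'e duality. The invariant $e(N)$ is the best bound
obtained from modules over oriented cobordism (Proposition~\ref{toomer}).
Theorem~\ref{main} says that, apart from a logarithm, \emph{there is no other
obstruction}. It needs no hypothesis on the fundamental group, the connectivity
or the normal bundle. The logarithm itself reflects a further obstruction, which
comes from the characteristic classes of the domain.

\begin{thm}\label{sharp}
Let $c\ge2$ and $n\ge(2c+1)2^{2c+3}$. There is a closed simply connected
$n$-manifold $N$ with $e(N)\le c+1$ such that $\cat M\ge2c$ for every map
$M\to N$ of odd degree. Hence the maximum of $\mu(N)-e(N)$ over $n$-manifolds is
at least $(\frac12-o(1))\log_2n$.
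\end{thm}

For normal maps the answer is more precise. Let $\Tor^n$ be the $n$-torus.

\begin{thm}\label{normal}
Let $N$ be a closed oriented manifold of dimension $n\ge2$, and put
$q=\cat(N\times\Tor^n)-n$. The least category of a manifold admitting a degree
one normal map onto $N$ is $q$ or $q+1$.
\end{thm}
Thus, up to one unit, Rudyak's inequality for normal maps onto $N$ is equivalent
to Ganea's equality $\cat(N\times\Tor^n)=\cat N+n$. The lower bound in
Theorem~\ref{normal} is a variant of the results on products
in~\cite{Ru2,DS}; the new part is the upper bound.

The proof of Theorem~\ref{main} has two steps. Surgery turns a map of category
$k$ into a manifold of category at most $k+1$, provided that the map also
carries the normal bundle. Surgery was used to control the category
in~\cite{DKR,DS}, and our covering argument extends Dranishnikov's
estimate~\cite{D}. The main step is to show that carrying the normal bundle
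costs only $\log_2n$. For this we split off, from the $j$-th smash power of a
stunted projective spectrum, a summand that agrees with $BP$ or $H\Z$ in a range
exponential in $j$. The algebra of the splitting is that of the Steinberg
idempotent, and is due in essence to Mitchell and Priddy~\cite{MP} and to Kuhn
(see~\cite{K}); related real splittings appear in~\cite{KZ}. We realize it on
smash powers at every prime, using the transfer for $U(2)$ when the prime is odd.

\section{Preliminaries}
Manifolds are smooth, closed and oriented unless we say otherwise. The target
$N$ and the manifolds whose category we take are connected; other domains need
not be. Throughout, $n\ge2$ is the dimension and $m=\lfloor n/2\rfloor$. A map
is $d$-connected if its homotopy fiber is $(d-1)$-connected.

\subsection{The Toomer invariant}
Let $p_k:G_k(N)\to N$ be the $k$-th Ganea fibration. Its fiber
$*^{k+1}\Omega N$ is $(k-1)$-connected, and a map to $N$ has category at most
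$k$ exactly when it lifts to $G_k(N)$~\cite{CLOT}.
\begin{defn}
The \emph{Toomer invariant in oriented bordism} $e(N)$ is the least $k$ such
that $[N]$ lies in the image of $\Omega^{SO}_n(G_k(N))\to H_n(N;\Z)$.
\end{defn}
Equivalently, $e(N)$ is the least category of a degree one \emph{map} onto $N$.
So $1\le e(N)\le\mu(N)\le\cat N$. The next statement compares $e(N)$ with the
invariants used in~\cite{Ru2}.
\begin{prop}\label{toomer}
We have $e(N)\le k$ if and only if
$p_k^*:\mathcal E^*(N)\to\mathcal E^*(G_k(N))$ is injective for every
$MSO$-module spectrum $\mathcal E$.
\end{prop}
\begin{proof}
For a degree one map $f$, the composite $f_!f^*$ is multiplication by
$f_!(1)\in MSO^0(N)$. This class restricts to $1$ at a point, so it is a unit.
Thus $f^*$ is injective, and so is $p_k^*$ if $f$ lifts to $G_k(N)$.
Conversely, let $\mathcal E$ be the cofiber of
$MSO\wedge G_k(N)_+\to MSO\wedge N_+$. The tautological class in
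$\mathcal E^0(N)$ is killed by $p_k^*$. If it is zero, then $p_k$ is surjective
in bordism.
\end{proof}

\subsection{Category and connectivity}
For $d=2$ and an aspherical $X$, the following is essentially the estimate
of~\cite{D}.
\begin{prop}\label{mix}
Let $K$ be a finite polyhedron of dimension at most $n$, let $f:K\to N$ be a
map, and let $g:N\to X$ be a $d$-connected map of connected complexes, $d\ge1$.
If $\cat(gf)\le k\le n$, then
$$\cat f\le k+\lfloor(n-k)/d\rfloor .$$
In particular, if $g$ is $m$-connected and $\cat(gf)\le k$ with $k\ge2$, then
$\cat f\le k+1$.
\end{prop}
\begin{proof}
Let $U_0,\dots,U_k$ be an open cover on whose members $gf$ is null-homotopic.
Triangulate $K$ so finely that the closed star of each vertex lies in some
$U_i$, and label the vertex by such an $i$. For a simplex $\sigma$ let
$\kappa(\sigma)$ be its set of labels, and put
$$c(\sigma)=|\kappa(\sigma)|-1,\qquad \epsilon(\sigma)=\dim\sigma-c(\sigma).$$
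Both functions are nondecreasing under inclusion of simplices. Give the
barycenter of $\sigma$ the color $c(\sigma)+\lfloor\epsilon(\sigma)/d\rfloor$.
Since $c+\lfloor(n-c)/d\rfloor$ is nondecreasing in $c$, the colors lie between
$0$ and $k+\lfloor(n-k)/d\rfloor$.

Let $K_t$ be the full subcomplex of the barycentric subdivision on the vertices
of color $t$. If $\sigma\subset\tau$ have the same color, then
$\kappa(\sigma)=\kappa(\tau)$ and $\dim\tau-\dim\sigma<d$. Therefore
$\dim K_t<d$, and each component of $K_t$ lies in one $U_i$. So $gf$ is
null-homotopic on $K_t$, and so is $f$ because $g$ is $d$-connected. The open
stars of the $K_t$ cover $K$ and deform onto the $K_t$. This proves the
inequality. The last claim follows from $n-k<2m$; it is trivial if $k>n$.
\end{proof}

\subsection{Surgery}
A map $h:M\to X$ is \emph{normal} with respect to a stable vector bundle $\xi$
on $X$ if the stable normal bundle $\nu_M$ is identified with $h^*\xi$. We use
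only surgery below the middle dimension.
\begin{thm}[{\cite[Theorem 1.2]{W}}]\label{wall}
A normal map from an $n$-manifold to a finite connected complex can be made
$m$-connected by finitely many surgeries on spheres of dimension less than $m$.
\end{thm}

\subsection{Thom spectra}\label{spectra}
We write $Y^\xi$ for the Thom spectrum of a virtual bundle and $\Sph$ for the
sphere spectrum. We use the following facts about $MSO$
(see~\cite{Ru3}). At an odd prime it is a wedge of suspensions of $BP$, and
$H^*(BP;\F_p)$ has a basis of admissible reduced powers $P^I$. At $2$ it is a
wedge of Eilenberg--MacLane spectra, and the annihilator of its Thom class in
the Steenrod algebra $A$ is $ASq^1$.

Let $\phi$ be a self-map of a $p$-complete, bounded below spectrum of finite
type, and suppose that $\phi^*$ is idempotent in mod $p$ cohomology. Then the
completed telescope of $\phi$ is a wedge summand, and its inclusion induces the
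projection $\phi^*$ onto the image of $\phi^*$.

We also need two classical results at the prime $2$. The first is Adams' form of
the Kahn--Priddy theorem.
\begin{thm}[\cite{KP,A}]\label{kp}
Two $2$-local maps $\Sigma^\infty\RP^\infty\to\Sph$ that are nonzero on $\pi_1$
differ by a self-equivalence of $\Sigma^\infty\RP^\infty$.
\end{thm}
The hypothesis means that $Sq^2$ is nonzero on the bottom class of the cofiber.
Let $SP^a$ be the $a$-th symmetric power of $\Sph$. There are products
$SP^a\wedge SP^b\to SP^{ab}$ of degree one on the bottom cell.
\begin{thm}[\cite{N}; see also \cite{MP}]\label{sp}
The module $H^*(SP^{2^i};\F_2)$ is the quotient of $A/ASq^1$ with basis the
admissible $Sq^I$ of length at most $i$ that have no entry equal to $1$.
Moreover, $SP^2/\Sph\simeq\Sigma^{\infty+1}\RP^\infty$.
\end{thm}

\subsection{The Steinberg idempotent}
We include proofs, since we need this material in a particular form. Fix a prime
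$p$, and write $P^i$ for $Sq^i$ if $p=2$. Invert all nonzero linear forms in
$\F_p[x_1,\dots,x_j]$. The operations $P^i$ act on the resulting ring by the
Cartan formula and the rule $\sum_iP^i\ell=\ell+\ell^p$ for linear forms $\ell$.
They commute with linear substitutions. Let $R_j$ be the subspace of those $f$
for which
$$f(a_1x_1,\dots,a_jx_j)=(a_1\cdots a_j)^{-1}f\qquad(a_i\in\F_p^\times).$$
It contains $U=(x_1\cdots x_j)^{-1}$ and
$H_j=U\cdot\F_p[x_1^{p-1},\dots,x_j^{p-1}]$.

Let $s_a$ exchange $x_a$ and $x_{a+1}$. Let $u_{ab}$ be the sum over $c\in\F_p$
of the substitutions $x_b\mapsto x_b+cx_a$. Put $u_a=u_{a,a+1}$ and
$E_a=(1+s_a)u_a$. These operators preserve $R_j$. When $j=2$ we call the
variables $x,y$, so that
\begin{equation}\label{E}
E_1f=\sum_{c\in\F_p}\bigl(f(x,y+cx)+f(y,x+cy)\bigr).
\end{equation}
Put $z=\prod_c(y+cx)=y^p-x^{p-1}y$ and $\Delta=xz$. A linear substitution
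multiplies $\Delta$ by its determinant. Call $I=(i_1,\dots,i_j)$
\emph{admissible} if $i_a\ge pi_{a+1}\ge0$ for all $a$, and write
$x^{[I]}=\prod_a x_a^{(p-1)i_a-1}$.

\begin{prop}\label{st}
\begin{enumerate}
\item[\rm(1)] On $R_j$ the $E_a$ are idempotents that fix $U$ and satisfy the
braid relations.
\item[\rm(2)] If $I$ is admissible, the lexicographically leading term of $P^IU$
is $\pm x^{[I]}$.
\item[\rm(3)] The image of $R_2\cap\Delta^{-1}\F_p[x,y]$ under $E_1$ has basis
$P^IU$, with $I=(i_1,i_2)$ admissible.
\item[\rm(4)] The $E_a$ preserve $H_j$. Some product $E$ of them is an
idempotent, and $EH_j$ has basis $P^IU$, with $I=(i_1,\dots,i_j)$ admissible.
\end{enumerate}
\end{prop}
\begin{proof}
(1) In two variables, $u_1U=x^{p-1}U/(x^{p-1}-y^{p-1})$, so $E_1U=U$. Twist the
substitution action of $GL_2(\F_p)$ by the determinant. For $f\in R_j$, the
element $g=u_1f$ is invariant under the Borel subgroup. Its sum over the $p+1$
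cosets is $g-u_1s_1g$. This sum is invariant under the whole group, so it is
killed by $1+s_1$. Thus
\begin{equation}\label{idem}
(1+s_1)(u_1s_1u_1-u_1)=0\quad\text{on }R_j .
\end{equation}
Since $u_1^2=0$, we get $E_1^2=E_1$.

The operators $E_a$ and $E_b$ commute if $|a-b|>1$. Let $u=u_1u_2u_{13}$ be the
sum of the elements of the unitriangular group in three variables; the order of
the factors is irrelevant. Multiplying out in that group gives
\begin{align*}
u_1u_2u_1&=u-u_1u_{13}, & u_1u_2s_1u_1&=u_1s_1u_1u_{13},\\
u_1s_2u_2u_1&=s_2u, & u_1s_2u_2s_1u_1&=s_2s_1u .
\end{align*}
Together with \eqref{idem} this yields
$$E_1E_2E_1=(1+s_1)(1+s_2+s_2s_1)u=\sum_{w\in\Sigma_3}wu .$$
The same computation with the indices $1$ and $2$ of $s_a,u_a$ exchanged gives
the same value for $E_2E_1E_2$.

(2) Write $U=x_1^{-1}U'$ and $I'=(i_2,i_3,\dots)$. We claim that the part of
$P^IU$ of highest degree in $x_1$ is $\pm x_1^{(p-1)i_1-1}P^{I'}U'$. By
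induction on the length, $P^{I'}U$ is $x_1^{-1}P^{I'}U'$ plus terms with
$x_1$-exponent $(p-1)a-1$, where $1\le a\le i_2$. Apply $P^{i_1}$. The first
term contributes the asserted part, since
$P^ix_1^{-1}=(-1)^ix_1^{(p-1)i-1}$. In the other terms instability allows $a$ to
increase at most to $pa-1<i_1$. This proves the claim, and (2) follows by
induction on $j$.

(3) For $f\in R_2\cap\Delta^{-1}\F_p[x,y]$, the polynomial $\Delta u_1f$ is
Borel invariant, so it lies in $\F_p[x^{p-1},z^{p-1}]$. The operator $1+s_1$
kills $\Delta^{-1}\F_p[x,y]^{GL_2}$, and the Dickson algebra $\F_p[x,y]^{GL_2}$
is polynomial on generators of degrees $p(p-1)$ and $(p+1)(p-1)$. Record degree
$(p-1)i-2$ by $t^i$. The Poincar\'e series of the image is then bounded
coefficientwise by
$$t^{-1}\left(\frac1{(1-t)(1-t^p)}-\frac1{(1-t^p)(1-t^{p+1})}\right)
=\frac1{(1-t)(1-t^{p+1})}.$$
This series counts admissible pairs. The corresponding $P^IU$ lie in the image
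by (1) and are independent by (2).

(4) By (3), $E_1$ preserves $H_2$, so $E_a$ preserves $H_j$. Let $E$ be the
product of the $E_a$ along a reduced word for the longest permutation. By (1) it
does not depend on the word, and such a word can begin with any letter. Hence
$E_aE=E$, and $E$ is an idempotent whose image is the common fixed space of the
$E_a$. This space contains the $P^IU$. Let $f\ne0$ be a homogeneous fixed
element of $H_j$, with leading monomial $x^{[I]}$. Extract the coefficient of
the part of $x^{[I]}$ not involving $x_a,x_{a+1}$. It is a fixed element of
$H_2$, so (2) and (3) give $i_a\ge pi_{a+1}$. Thus $I$ is admissible. Subtract a
multiple of $P^IU$ from $f$ and repeat.
\end{proof}

\section{Main Result}
\begin{lemm}\label{surg}
Let $h:M_0\to B$ be a normal map from an $n$-manifold to a connected complex,
with $\cat h\le k$ and $k\ge2$. Then $h$ is normally bordant to a map from a
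connected manifold $M$ with $\cat M\le k+1$.
\end{lemm}
\begin{proof}
Cover $M_0$ by subpolyhedra $A_0,\dots,A_k$ on which $h$ is null-homotopic. We
may add one common point to all of them. Attach a cone to $M_0$ along each
$A_i$. The result is a finite connected complex $X$ with $\cat X\le k$, and $h$
extends over $X$. Pull the bundle back to $X$. By Theorem~\ref{wall}, the
inclusion $M_0\to X$ is normally bordant to an $m$-connected map $g:M\to X$.
Since $\cat g\le k$, Proposition~\ref{mix} applies to the identity of $M$.
\end{proof}

To apply this to an arbitrary degree one map we must take $B=N\times BSO$, and so
we must control the category of the Gauss map. In the next two lemmas spectra
are completed at $p$, and cohomology has coefficients in $\F_p$. Let $L$ and
$\lambda$ be the canonical line bundles over $\CP^\infty$ and $\RP^\infty$.
Define
$$T=\Sigma^2(\CP^\infty)^{-L}\quad(p\text{ odd}),\qquad
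T=\Sigma\fib\bigl((\RP^\infty)^{-\lambda}\to\Sph\bigr)\quad(p=2).$$
The map to $\Sph$ is the zero section
$(\RP^\infty)^{-\lambda}\to\Sigma^\infty\RP^\infty_+$ followed by the
projection. In both cases the bottom cell of $T$ has dimension $0$. We identify
the Thom class of a negative bundle with the inverse of the Euler class. Then
$H^*(T^{\wedge j})=U\cdot\F_p[x_1,\dots,x_j]$ for odd $p$. For $p=2$ it is the
quotient $\bar H_j$ of $H_j$ by the monomials in which some exponent is zero.

\begin{lemm}\label{T}
There are a connected suspension $Y_1$ of finite type, an oriented virtual
bundle $\xi_1$ of rank $0$ on it, and a map $T\to Y_1^{\xi_1}$ that is an
isomorphism on $H^0$. If $p=2$, then also $T\simeq SP^2$.
\end{lemm}
\begin{proof}
Let $p$ be odd and let $H$ be the Hopf bundle on $S^2$, with Euler class $t$.
The zero section gives a map
$$(\CP^\infty)^{-L}\wedge S^2_+=(\CP^\infty\times S^2)^{-L}
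\longrightarrow(\CP^\infty\times S^2)^{L\otimes H-L}.$$
It pulls the Thom class back to $(x+t)x^{-1}$. On the wedge summand
$T=(\CP^\infty)^{-L}\wedge S^2$ this is the bottom class $tx^{-1}$. Finally,
$L\otimes H-L$ is pulled back from $Y_1=\CP^\infty_+\wedge S^2$.

For $p=2$ take $Y_1=\RP^\infty\wedge S^1$ and
$\xi_1=(\lambda-1)\otimes(\lambda|_{S^1}-1)$, so that $w_1=0$ and $w_2\ne0$.
Each of $T$, $Y_1^{\xi_1}$ and $SP^2$ is the cofiber of a map
$\Sigma^\infty\RP^\infty\to\Sph$, with $Sq^2$ nonzero on the bottom class. They
are equivalent by Theorem~\ref{kp}.
\end{proof}

\begin{lemm}\label{realize}
If $p$ is odd, some self-map $\pi$ of $T$ induces the projection onto $H_1$, and
some self-map of $T\wedge T$ induces $E_1$ on $H_2$. If $p=2$, then $E_1$
descends to $\bar H_2$ and is induced there by a self-map of $T\wedge T$.
\end{lemm}
\begin{proof}
Suppose first that $p$ is odd. For $0<a<p$, the $a$-th power map of circle
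bundles is a $p$-local fiber homotopy equivalence from $L$ to $L^a$. So we have
a map $(\CP^\infty)^{-L}\simeq(\CP^\infty)^{-L^a}\to(\CP^\infty)^{-L}$. After
rescaling by a unit it gives a self-map $\psi_a$ of $T$ with
$\psi_a^*f=af(ax)$. Put $\pi=-\sum_a\psi_a$.

Regard $B=\CP^\infty\times\CP^\infty$ as the projectivization of the universal
bundle $V$ on $BU(2)$. Then $V$ pulls back to $L_1\oplus L_2$, and the vertical
tangent bundle is $\tau=L_1^{-1}\otimes L_2$. Consider the composite
$$\vartheta:\ B^{-L_1-L_2}\to BU(2)^{-V}\to B^{-L_1-L_2-\tau}\to
B^{-L_1-\tau}\to B^{-L_1-L_2}.$$
The maps are the projection, the Pontryagin--Thom transfer, the zero section of
$L_2$, and the map classifying the pair $(L_1,\tau)$. The transfer induces
integration over the fiber, which sends a polynomial $F$ to
$(F(x,y)-F(y,x))/(y-x)$. Hence $\vartheta$ gives a self-map of $T\wedge T$ with
$$\vartheta^*f=f(x,y-x)+f(y,x-y).$$
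For $f\in H_2$ we have $ab\,f(ax,by-ax)=f(x,y-ab^{-1}x)$. Summing over
$a,b\ne0$, and treating the second term likewise, we obtain
$$(\pi\wedge\pi)^*\vartheta^*f=-\sum_{c\ne0}\bigl(f(x,y+cx)+f(y,x+cy)\bigr).$$
By \eqref{E}, $E_1=1+s_1-(\pi\wedge\pi)^*\vartheta^*$ on $H_2$. The operator
$s_1$ is induced by exchanging the factors, so this settles the odd case.

Now let $p=2$. We have $E_1x^a=0$ and $E_1y^a=x^a+y^a$, so $E_1$ descends to
$\bar H_2$. Let $\lambda_1,\lambda_2,\lambda_3$ be the line bundles of the
nontrivial characters of $(\Z/2)^2$. Let $X_i$ be the copy of
$(\RP^\infty)^{-\lambda}$ belonging to the $i$-th character, and put
$$X_{12}=B(\Z/2)^2{}^{\,-\lambda_1-\lambda_2}=X_1\wedge X_2,\qquad
X_{123}=B(\Z/2)^2{}^{\,-\lambda_1-\lambda_2-\lambda_3}.$$
Zero sections and projections give compatible maps $X_{123}\to X_i\to\Sph$ and
$X_{123}\to X_{12}\to X_1,X_2$. In cohomology these are inclusions of submodules
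of $H^*X_{123}=\Delta^{-1}\F_2[x,y]$. Form the homotopy pullback
$Q=X_1\times_{\Sph}X_2\times_{\Sph}X_3$ and put $X'=\fib(X_{123}\to Q)$. The
group $\Sigma_3=GL_2(\F_2)$ permutes the characters, so it acts on $X'$. There
is a map
$$\Sigma^2X'\to\Sigma^2\fib(X_{12}\to X_1\times_{\Sph}X_2)=T\wedge T.$$

The proof of \eqref{idem} shows that $E_1$ is an idempotent of $\F_2[\Sigma_3]$.
Let $Z'$ be the summand of $\Sigma^2X'$ that it defines, and let
$i:Z'\to T\wedge T$ be the restriction of the map above. The module $H^*Q$ is
$\bigoplus_iH^*X_i$ with the three classes $1$ identified. So $E_1H^*Q$ has
basis $x^a+y^a$ with $a\ge-1$, $a\ne0$, and it injects into $H^*X_{123}$. These
basis elements are $Sq^1U$ and $Sq^{a+1}Sq^1U$ for $a\ge1$. Apply $E_1$ to the
cohomology sequence of $X'$ and use Proposition~\ref{st}(3). We find that
$$H^*Z'=E_1H^*X_{123}/E_1H^*Q$$
has basis $Sq^IU$, where $I$ is an admissible pair with no entry $1$. Moreover,
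$i^*f$ is the class of $E_1f$.

Let $\rho:T\wedge T\simeq SP^2\wedge SP^2\to SP^4$ be the product. By
Theorem~\ref{sp}, $\rho i$ is an isomorphism in cohomology, hence an
equivalence. The map $i(\rho i)^{-1}\rho$ induces $E_1$ on $\bar H_2$.
\end{proof}

The next lemma is the heart of the proof. Its spectra are not completed, and
$MSO^{(n)}$ denotes a finite $n$-skeleton with one $0$-cell.

\begin{lemm}\label{split}
Suppose that $j\ge1$ and $n\le2^{j+2}-3$. For every prime $p$ there are a
connected complex $Y$ with $\cat Y\le j$, an oriented virtual bundle $\xi$ of
rank $0$ on $Y$, and a map $MSO^{(n)}\to Y^\xi$ whose degree on the bottom cell
is prime to $p$.
\end{lemm}
\begin{proof}
Complete at $p$. By Lemma~\ref{realize}, the idempotent $E$ of
Proposition~\ref{st}(4) is induced by a self-map of $T^{\wedge j}$. For odd $p$
it is preceded by the projection onto $H_j$, and for $p=2$ it acts on
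$\bar H_j$. Let $Z$ be the corresponding summand. Then $H^*Z$ is spanned by the
$P^IU$ with $I$ admissible of length at most $j$.

Put $K=BP$ for odd $p$ and $K=H\Z$ for $p=2$. There are maps $MSO\to K$ and
$T^{\wedge j}\to MSO\to K$ that are isomorphisms on $H^0$; for the second use
Lemma~\ref{T}. The induced map $H^*K\to H^*Z$ is onto. By
Proposition~\ref{st}(2), it is injective on the span of the admissible basis
elements of length at most $j$. For $p=2$ note that these have no entry $1$, so
the leading monomials $x^{[I]}$ survive in $\bar H_j$.

The first basis element of $H^*K$ of length $j+1$ is $P^{p^j}\cdots P^pP^1$ for
odd $p$, and $Sq^{2^{j+1}}\cdots Sq^4Sq^2$ for $p=2$. In both cases its degree
is $2(p^{j+1}-1)>n$. So the cofiber of $Z\to K$ is $n$-connected, and
$MSO^{(n)}\to K$ lifts to $Z$.

Let $Y=Y_1^j$ and $\xi=\xi_1\times\dots\times\xi_1$. The composite
$MSO^{(n)}\to Z\to T^{\wedge j}\to(Y^\xi)^\wedge_p$ has unit degree on the
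bottom cell. It is an element of $[MSO^{(n)},Y^\xi]\otimes\Z_p$, so some
integral map has degree prime to $p$.
\end{proof}

\begin{thm}\label{general}
Let $B$ be a connected complex, and let $\alpha\in H_n(B;\Z)$ be represented by
a map $M_0\to B$ of category at most $k$, where $k\ge1$. Then $\alpha$ is
represented by a connected manifold $M$ with
$$\cat M\le k+\lfloor\log_2(n+2)\rfloor.$$
\end{thm}
\begin{proof}
Put $j=\lfloor\log_2(n+2)\rfloor-1$, so that $j\ge1$ and $n\le2^{j+2}-3$. As in
Lemma~\ref{surg}, the map $M_0\to B$ factors through a finite connected complex
$X$ with $\cat X\le k$. Its bordism class in $\pi_n(X_+\wedge MSO)$ comes from
$\pi_n(X_+\wedge MSO^{(n)})$.

For a prime $p$, apply the map of Lemma~\ref{split}, whose degree we call $d_p$.
We obtain an element of $\pi_n(X_+\wedge Y^\xi)$. By the Pontryagin--Thom
construction it is an oriented manifold $M_p\to X\times Y$ whose normal bundle
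is pulled back from $\xi$, and which represents $d_p\alpha$ in $B$. The map
$M_p\to B\times BSO$ whose second coordinate is the Gauss map factors through
$X\times Y$. So it has category at most $k+j$.

Since $p\nmid d_p$, some finite integral combination of the $d_p$ equals $1$.
The corresponding disjoint union of copies of the $\pm M_p$ represents $\alpha$,
and its map to $B\times BSO$ still has category at most $k+j$. This map is
normal with respect to the universal bundle. Lemma~\ref{surg} gives a
representative of $\alpha$ with $\cat M\le k+j+1$.
\end{proof}

Theorem~\ref{main} is the case $B=N$, $\alpha=[N]$, $k=e(N)$. We turn to the
sharpness of its error term. For a connected complex $X$ with finite skeleta,
embed a simplicial model of $X^{(m)}$ in $\mathbb R^{n+1}$, and let $N_n(X)$ be
the boundary of a smooth regular neighborhood. By general position the
projection $N_n(X)\to X$ is $m$-connected.

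\begin{lemm}\label{thom}
Let $X$ be the Thom space of an oriented bundle $V$ of positive rank over a
connected complex $Y$. Suppose that the Euler class of the $c$-fold sum $cV$
vanishes in $MSO^*(Y)$, where $c\ge2$. If there is an $m$-connected map
$g:N\to X$, then $e(N)\le c+1$.
\end{lemm}
\begin{proof}
Choose a compact codimension zero submanifold $N_1\subset N$ that contains
$g^{-1}(Y)$ in its interior and misses $g^{-1}(\infty)$. On $N_1$ the map $g$
covers a map to $Y$. Let $S\to N_1$ be the sphere bundle of the pullback of
$cV$. By the Gysin sequence, the map
$$\Omega^{SO}_n(S,S|_{\partial N_1})\to\Omega^{SO}_n(N_1,\partial N_1)$$
is onto. Let $(M_1,\partial M_1)$ represent a preimage of the identity of $N_1$.
Then $\partial M_1\to\partial N_1$ is bordant to the identity. Glue $M_1$ to
$N\setminus\operatorname{int}N_1$ by this bordism. This gives a degree one map
$f:M\to N$.

Over $M_1$ the bundle $V$ has $c$ sections without a common zero. Where one of
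them is nonzero, translation along it deforms $gf$ to $\infty$. The rest of $M$
is mapped into the contractible set $X\setminus Y$. Thus $\cat(gf)\le c$, and
$\cat f\le c+1$ by Proposition~\ref{mix}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Put $r=2^{2c+1}$ and $d=2rc$, so that $m\ge2d+2r$. Let $V$ be the universal
bundle over $BU(r)$, and let $Y$ be the homotopy fiber of the map
$BU(r)\to MSO(d)$ given by the zero section of $cV$. Let $X$ be the Thom space
of $V$ over $Y$, and let $N=N_n(X)$. This manifold is simply connected, and
$e(N)\le c+1$ by Lemma~\ref{thom}.

Write $Z$ for the Thom space $MU(r)$, and treat the maps $N\to X\to Z$ as
inclusions. Cohomology has coefficients in $\F_2$. Let $\Lambda$ be the exterior
algebra on the Milnor primitives $Q_1,\dots,Q_{2c}$, and put
$\theta=Q_1\cdots Q_{2c}$. The $Q_i$ are derivations and act trivially on
$H^*Z$. Also $\deg\theta\le2r-2$.

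\emph{Step 1: the pair $(Z,N)$.} The map $\Sigma\Omega MSO(d)\to MSO(d)$ is
$(2d-1)$-connected. Hence the relative Serre spectral sequence of $(BU(r),Y)$
and the Thom isomorphism give a $\Lambda$-linear identification
$$H^*(Z,N)\cong\tilde H^*(Z)\otimes H^*(\Sigma^dMSO)
\quad\text{in degrees at most }2d+2r-2 .$$
The connected $\Lambda$-module coalgebra $H^*MSO$ is free over $\Lambda$. Indeed,
$\theta Sq^1\ne0$, so $\theta$ does not kill the Thom class, and the
Milnor--Moore theorem~\cite{MM} applies. In a free $\Lambda$-module the kernel
of $\theta$ is the sum of the images of the $Q_i$. We conclude:
\begin{equation}\label{ker}
\text{a class in $H^{2d}(Z,N)$ killed by $\theta$ restricts to zero in $H^{2d}(Z)$.}
\end{equation}
Let $U\in H^{2r}(Z)$ and $\iota\in H^d(\Sigma^dMSO)$ be the Thom classes. The
class $a=U^c\otimes\iota\in H^{2d}(Z,N)$ restricts to $U^{2c}\ne0$.

\emph{Step 2: consequences of small category.} Suppose that $f:M\to N$ has odd
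degree and $\cat M<2c$. Then all $2c$-fold products of reduced classes vanish on
$M$, in any multiplicative theory. In particular, the $2c$-th power of the
complex cobordism Thom class of $Z$ lifts to $MU^{2d}(Z,M)$. The mod $2$
reduction $v$ of a lift restricts to $U^{2c}$. It satisfies $Q_iv=0$, because
$H^*MU$ is concentrated in even degrees.

Write $f^*a-v=\delta y$ with $y\in H^{2d-1}(M)$. Since $Q_ia$ restricts to zero
on $Z$, we have $Q_ia=\delta b_i$ for some $b_i\in H^*N$. The difference
$Q_iy-f^*b_i$ is killed by $\delta$, so it comes from $H^*Z$. After changing
$b_i$ we may assume that $Q_iy=f^*b_i$. Thus $Q_Jy\in f^*H^*N$ for every
nonempty set $J$ of indices, where $Q_J=\prod_{i\in J}Q_i$. For
$b=Q_2\cdots Q_{2c}b_1$ we have
$$\theta y=f^*b,\qquad\theta a=\delta b .$$

Let $\zeta=\nu_M-f^*\nu_N$, with Thom class $U_\zeta$, and let $s_k$ denote the
$k$-th power sum of its Stiefel--Whitney roots. Then
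$Q_iU_\zeta=s_{2^{i+1}-1}U_\zeta$. For odd $k$ the class
$Q_is_k=s_{k+2^{i+1}-1}$ is a square, and $Q_i$ kills squares. By induction,
$\theta U_\zeta$ is $U_\zeta$ times a sum of products of $2c$ classes of
positive degree. Hence $\theta U_\zeta=0$.

\emph{Step 3: the contradiction.} The Pontryagin--Thom map
$\Sigma^\infty N_+\to M^\zeta$ induces $f_!:H^*(M^\zeta)\to H^*N$. This
homomorphism is $H^*N$-linear, commutes with the $Q_i$, and takes $U_\zeta$ to
$1$. Apply it to
$$\theta(yU_\zeta)=\sum_JQ_Jy\cdot Q_{J^c}U_\zeta .$$
The term with $J$ empty is zero. Every other term gives a multiple of
$Q_{J^c}(1)$, which is zero unless $J^c$ is empty. Therefore $\theta y'=b$,
where $y'=f_!(yU_\zeta)$. It follows that $\theta(a-\delta y')=0$. But
$a-\delta y'$ restricts to $U^{2c}\ne0$, which contradicts \eqref{ker}.

Thus $\mu(N)-e(N)\ge c-1$. For a given large $n$ we can take
$2c=\log_2n-O(\log\log n)$.
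\end{proof}

It remains to treat normal maps. Let $q(N)$ be the least category of a degree
one normal map onto $N$, for any bundle on $N$. The identity is normal, so
$1\le q(N)\le\cat N$.

\begin{lemm}\label{torus}
We have $q(N)=\cat(N\times\Tor^n)-n$.
\end{lemm}
\begin{proof}
We first show that $q(N\times S^1)=q(N)+1$. The product inequality gives
$\le$. Conversely, let $(F_1,F_2):P\to N\times S^1$ be a degree one normal map
of category $k+1$. Cover $P$ by subpolyhedra $A_0,\dots,A_{k+1}$ on which it is
null-homotopic. Deform $F_2$ to a smooth map that is constant on $A_0$, and let
$M$ be the preimage of a different, regular value. Then $F_1|_M$ is a degree one
normal map onto $N$. It has category at most $k$, since $M$ misses $A_0$.

Next we show that $\cat N=q(N)$ whenever $n\le2q(N)-2$. This is a version of the
argument of~\cite{DS}. Put $k=q(N)$, so that $k\ge n-m+1$, and let $f:M\to N$ be
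a degree one normal map that lifts to $G_k(N)$. Make $f$ $m$-connected by
Theorem~\ref{wall}. The trace of the surgeries is obtained from $M$ by attaching
cells of dimension at most $m$. The fiber $F$ of $p_k$ is $(k-1)$-connected, so
the lift extends over the trace. We may therefore assume that $f$ itself is
$m$-connected.

The obstructions to extending the lift to a section of $p_k$ lie in the groups
$H^{i+1}(N,M;\pi_iF)$ with $i\ge k$. By Poincar\'e duality with local
coefficients, such a group is the kernel of $f_*$ on $H_{n-i}$. It vanishes
because $n-i<m$. Thus $\cat N\le k$.

Finally, $N\times\Tor^n$ has dimension $2n$, and
$q(N\times\Tor^n)=q(N)+n\ge n+1$. So the second assertion applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normal}]
By Lemma~\ref{torus}, $q=q(N)$, and this gives the lower bound. If $q\ge2$, the
upper bound is Lemma~\ref{surg} with $B=N$.

Suppose that $q=1$. A degree one map is injective in cohomology with local
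coefficients, so all products of two such classes of positive degree vanish on
$N$. On a closed manifold every nonzero class with local coefficients has a
nonzero product with a class of complementary degree~\cite[\S2]{DKR}. Hence $N$
has no cohomology with local coefficients in degrees $0<i<n$. So $N$ is a
homotopy sphere, and we may take $M=N$.
\end{proof}

\begin{cor}
If Rudyak's inequality holds for all degree one maps onto $N$, then
$\cat N\le e(N)+\log_2(n+2)$. It holds for all degree one normal maps onto $N$
if $\cat(N\times\Tor^n)=\cat N+n$, and it fails for one of them if
$\cat(N\times\Tor^n)\le\cat N+n-2$.
\end{cor}

For maps of odd degree, ordinary homology suffices.

\begin{cor}
Let $k$ be the least integer such that an odd multiple of $[N]$ lies in the
image of $H_n(G_k(N);\Z)$. The least category of a manifold that maps to $N$
with odd degree lies between $k$ and $k+\log_2(n+2)$.
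\end{cor}
\begin{proof}
The lower bound follows by lifting to the Ganea space. Since $MSO$ is
$2$-locally a wedge of Eilenberg--MacLane spectra, every integral homology class
of $G_k(N)$ has an odd multiple represented by a manifold. Now apply
Theorem~\ref{general}.
\end{proof}

\begin{rmk}
The invariant $e(N)$ in Theorem~\ref{main} can be much smaller than $\cat N$.
Let $Y=S^{4j+1}/(\Z/4)$ be the lens space with canonical line bundle $L$, let
$X$ be the Thom space of $V=L^2$, and let $N=N_{8j+6}(X)$.

The bundle $2V$ extends over the $(4j+2)$-skeleton of $B\Z/4$, whose reduced
cobordism is $2$-primary torsion. Its integral Euler class there is
$4c_1(L)^2=0$. At the prime $2$ the unit of $MSO$ factors through $H\Z$, so the
cobordism Euler class vanishes too. Lemma~\ref{thom} gives $e(N)\le3$.

On the other hand, $\dim X=4j+3=m$, so $X$ is a homotopy retract of $N$. The
$(j+1)$-st power of the $K$-theory Thom class of $X$ corresponds to
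$$(1-L^2)^j\in K(Y)=\Z[L]/(L^4-1,(1-L)^{2j+1}).$$
This element maps to $2^j\ne0$ in $\Z[i]/(1-i)^{2j+1}$. Thus $\cat N\ge j+1$,
while $\mu(N)\le6+\log_2(j+1)$. So the bound of Conjecture~\ref{rud} is not
valid in general, and Theorem~\ref{main} gives the bound that replaces it.
\end{rmk}

\end{document}
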